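\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}

\title[Normality of minimal lc centers]{Normality of minimal log canonical centers in positive characteristic}
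\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract.} We determine the dimensions and the positive characteristics in which minimal log canonical centers are always normal. On threefolds they are normal in every odd characteristic; in particular, threefold plt centers are normal in characteristics $3$ and $5$. On the other hand, in every positive characteristic we use an $\alpha_p$-quotient to construct a fourfold pair whose minimal log canonical center is a cuspidal curve.
\end{quote}

\tableofcontents

\section{Introduction}

Many inductive arguments in birational geometry restrict a log canonical (lc) pair to one of its minimal lc centers. In characteristic $0$ such a center is normal. This was proved by Kawamata when the ambient variety is klt \cite{Kaw97}, and by Ambro and Fujino in general \cite{Amb03}, \cite[Theorem 9.1]{Fuj11}. In this article we decide, for every dimension and every prime $p$, whether the general statement holds in characteristic $p$.

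We begin with a positive result.

\begin{theoremintro}[Theorems \ref{thm:divisor} and \ref{thm:curve}]\label{intro:three}
Let $(X,\Delta)$ be a three-dimensional lc pair over an algebraically closed field of characteristic $p>2$. Then every minimal lc center of $(X,\Delta)$ is normal. In particular, if $(X,\Delta)$ is plt then $\fl{\Delta}$ is normal.
\end{theoremintro}

We do not assume that $X$ is $\bQ$-factorial or klt, nor that $\Delta$ has standard coefficients.

For $p>5$, the plt case is due to Hacon and Xu \cite{HX15}. One-dimensional centers were then treated by Das and Hacon under additional hypotheses on $X$ \cite{DH16}, and by Arvidsson and Posva in general \cite{AP}. For $p\leq 5$ and $X$ klt and $\bQ$-factorial, Hacon and Witaszek proved normality up to a universal homeomorphism \cite{HW}. For $p=2$, Cascini and Tanaka found a plt threefold with a non-normal center \cite[Theorem 1.1]{CT19}.

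The new cases of Theorem \ref{intro:three} are therefore $p=3$ and $p=5$. The latter answers the first question in the introduction of \cite{AP}. The former contrasts with an example from the same paper: in characteristic $3$, a non-minimal lc center on a threefold need not even be seminormal.

In dimension four, no lower bound on the characteristic helps.

\begin{theoremintro}[Theorem \ref{thm:example}]\label{intro:four}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $a\geq 2$ be prime to $p$. There exists a four-dimensional lc pair over $k$, whose boundary is a prime divisor, and whose unique minimal lc center is $\Spec k[x^p,x^a]$. There also exists an lc fivefold with zero boundary whose unique minimal lc center is a curve that is not seminormal.
\end{theoremintro}

Bernasconi had constructed non-normal plt centers in every characteristic, in dimension $2p+2$ \cite{Ber19}. Koll\'ar had found fourfold pairs in every characteristic with an lc center that is not weakly normal \cite{Kol23}; that center is the special fiber of a family of threefolds, and it is not minimal. In Theorem \ref{intro:four} the center is minimal and the dimension does not depend on $p$.

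Minimal lc centers on surfaces are regular by Lemma \ref{lem:plt}. Combining the two theorems with \cite{CT19} and taking products with affine spaces, we obtain the complete answer.

\begin{corollaryintro}
Let $k$ be an algebraically closed field of characteristic $p>0$. The minimal lc centers of all $n$-dimensional lc pairs over $k$ are normal if and only if $n\leq 2$, or $n=3$ and $p\neq 2$.
\end{corollaryintro}

\medskip
We now outline the proofs. Let $(X,S+B)$ be a plt threefold and let $T$ be the normalization of $S$. As in \cite{HX15, Das15}, we use the Cartier operator to produce functions on $T$ that extend to $X$. As in \cite{HX15, CGS16}, we study their leading terms along a Koll\'ar component $\Gamma\cong\bP^1$ over $T$. Two obstacles appear.

The first is that $B$ has arbitrary coefficients. The usual remedy requires flips, which we avoid. Instead we consider all anti-pluricanonical forms on $\Gamma$ that come from $X$, and we show that their asymptotic fixed part $\Sigma$ has standard coefficients. This is a Frobenius variant of Shokurov's saturation argument on curves \cite{Sho03}.

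The second is that $(\Gamma,\Sigma)$ need not be globally $F$-regular when $p\in\{3,5\}$. It becomes so, however, as soon as one coefficient $1-\frac1r$ is lowered to $1-\frac2r$. This is enough to extend all functions in the maximal ideal, and the constants extend trivially.

The same argument shows that restriction to $S$ of a $\bQ$-Cartier divisorial sheaf has a cokernel of length at most one at each point. The points where it is non-zero are special enough to be handled by Nadel vanishing on $S$. This takes the place of the Cohen--Macaulay properties used in \cite{BK23, Arv, AP}, which fail for $p\leq 5$, and lets us follow the strategy of those papers for one-dimensional centers.

For Theorem \ref{intro:four} we take the quotient of $\bA^2\times E$ by a free $\alpha_p$-action, where $E$ is a supersingular elliptic curve. The quotient is a smooth elliptic threefold containing a smooth divisor whose image in the base is cuspidal. We then pass to a relative cone. Cones over elliptic fibrations appear in \cite{Kol23, ABP}. Quotients by $\alpha_p$ whose formation does not commute with restriction to a divisor, including quotients of products with $E$, are used in \cite{Pos25} to construct non-$S_2$ fibers.

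\begin{question}
The following cases are not covered by our results.
\begin{enumerate}
\item Does Theorem \ref{intro:three} hold for all excellent threefolds of odd residue characteristic?
\item The varieties in Theorem \ref{intro:four} are not klt. If $X$ is klt and $p\gg\dim X$, are the minimal lc centers of an lc pair $(X,\Delta)$ normal?
\end{enumerate}
\end{question}

\section{Preliminaries}

\subsection{Conventions and notations}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item Varieties are integral and quasi-projective over $k$. Boundaries are effective $\bQ$-divisors, and Weil divisors have integer coefficients. For a $\bQ$-divisor $M$ we write $M_+$ for its positive part and $\{M\}$ for its fractional part. On a curve, $M(P)$ is the coefficient of $M$ at $P$.
\item For singularities of pairs and for the different we follow \cite{Kol13}. An \emph{lc place} is a divisor of discrepancy $-1$, exceptional or not, and its center is an \emph{lc center}. Minimality refers to inclusion. Threefold pairs have log resolutions \cite{CP}.
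\item Let $(X,S+B)$ be an lc threefold with $S$ prime, and let $T$ be the normalization of $S$. Restricting a log resolution to the strict transform of $S$ shows that $(T,\Diff_T(B))$ is lc, and that each of its lc centers maps onto an lc center of $(X,S+B)$. We call this \emph{adjunction}. In particular, if $S$ is a minimal lc center then $(T,\Diff_T(B))$ is klt.
\end{enumerate}

\subsection{Surfaces}
We need the following consequence of the classification of plt surface germs.

\begin{lemma}[{\cite[\S 3.3]{Kol13}}]\label{lem:plt}
Let $(U,\Delta)$ be a plt pair, where $U$ is the spectrum of an excellent normal local ring of dimension two, and assume that $C=\fl{\Delta}\neq 0$. Then $C$ is regular. Moreover there is $m\geq 1$ such that $mG$ is Cartier for every Weil divisor $G$, and such that $\Diff_C(0)$ has coefficient $1-\frac1m$.
\end{lemma}

Identify divisors on $C$ with their coefficients. For a Weil divisor $G$ not containing $C$ we have $G|_C\in\frac1m\bZ$, and therefore
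\begin{equation}\label{eq:index}
\{G|_C\}\leq \Diff_C(0),\qquad\text{and}\qquad
\Diff_C(0)+G|_C\geq 1\ \text{ if } G|_C>0.
\end{equation}

\begin{theorem}\label{thm:surfaces}
The following hold in every characteristic.
\begin{enumerate}
\item\label{s:kollar} Let $(T,\Theta)$ be a klt surface pair and $t\in T$ a closed point. There is a projective birational morphism $\pi\colon T'\to T$, an isomorphism away from $t$, such that $\Gamma=\pi^{-1}(t)_{\mathrm{red}}\cong\bP^1$ and $(T',\Gamma+\pi_*^{-1}\Theta)$ is plt.
\item\label{s:van} Let $T$ be a smooth surface, projective over an affine variety and with positive-dimensional image there. If $M$ is a relatively nef and big $\bQ$-divisor and $\{M\}$ has snc support, then $H^1(T,\sO_T(K_T+\lceil M\rceil))=0$.
\item\label{s:inv} Let $(T,C+\Theta)$ be a normal surface pair with $C$ a smooth curve. If all coefficients of $\Diff_C(\Theta)$ are less than $1$, then the pair is plt near $C$.
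\item\label{s:conn} Let $(T,\Theta)$ be a normal projective surface pair with $-(K_T+\Theta)$ ample. Then its non-klt locus is connected or empty.
\end{enumerate}
\end{theorem}

For \eqref{s:kollar} see \cite[\S 3]{HX15} and \cite{CGS16}. For the other items see \cite[Theorem 3.3 and \S 5]{Tan18}. In \eqref{s:kollar} we call $\Gamma$ a \emph{Koll\'ar component} of $(T,\Theta)$ at $t$, and $\Diff_\Gamma(\pi_*^{-1}\Theta)$ its \emph{different}. The different has coefficients less than $1$. Its degree is less than $2$, because $\Gamma^2<0$ and $\Gamma$ has positive log discrepancy.

\subsection{Dlt modifications}
Every threefold pair has a projective log resolution that carries a relatively ample exceptional divisor \cite{KW}. We call such a resolution \emph{good}. The existence of an ample exceptional divisor persists under further blow-ups of smooth centers.

The next result builds on \cite{HW} and has no restriction on $p$.

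\begin{theorem}[{\cite[Theorems 2 and 9]{Kol21}}]\label{thm:dlt}
Let $g\colon X'\to X$ be a good log resolution of an lc threefold $(X,\Delta)$. There is an MMP for $(X',g_*^{-1}\Delta+\Exc(g))$ over $X$ that ends with a projective birational morphism $f\colon Y\to X$ with the following properties. Write $E=\sum_jE_j$ for the reduced exceptional divisor of $f$.
\begin{enumerate}
\item The pair $(Y,f_*^{-1}\Delta+E)$ is dlt and crepant over $(X,\Delta)$.
\item The $E_j$ are $\bQ$-Cartier, and they are exactly the transforms of the $g$-exceptional lc places.
\item There are integers $a_j>0$ such that $-\sum_ja_jE_j$ is Cartier and $f$-ample.
\end{enumerate}
\end{theorem}

Here crepancy, the list of surviving divisors and the positivity of the $a_j$ follow from the negativity lemma. By the last item, every positive-dimensional fiber of $f$ lies in $E$.

\begin{lemma}\label{lem:perturb}
Let $(Y,\Delta)$ be a dlt threefold and let $V$ be a sum of distinct components of $\fl{\Delta}$. There is a Cartier divisor $M\geq -V$ such that, for rational $0<\epsilon\ll 1$, the pair $(Y,\Delta+\epsilon M)$ is lc and its lc centers are those of $(Y,\Delta)$ that are not contained in $V$.
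\end{lemma}
\begin{proof}
Take $M$ Cartier with $\sO_Y(M+V)$ globally generated. There are finitely many lc centers, and $Y$ is smooth at their generic points. So we can move $M$ in its class until $M+V$ is effective and contains no lc center. The multiplicity of $M$ along an lc place is then negative if the center lies in $V$, and zero otherwise. The statement can now be read off from a log resolution of $(Y,\Supp\Delta\cup\Supp M)$.
\end{proof}

For $\bQ$-factorial plt pairs the following lemma is contained in \cite{HW}.

\begin{lemma}\label{lem:unibranch}
On an lc threefold $(X,\Delta)$, two distinct prime divisors that are minimal lc centers are disjoint. The normalization morphism of such a divisor is bijective.
\end{lemma}
\begin{proof}
The second statement follows from the first, applied on \'etale neighbourhoods. Suppose that two such divisors $S_1\neq S_2$ pass through a closed point $x$.

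Let $f\colon Y\to X$ be as in Theorem \ref{thm:dlt}. If $\dim f^{-1}(x)>0$, then $f_*^{-1}S_1$ meets some $E_j$. As $E_j$ is $\bQ$-Cartier, they meet along a curve, and this curve is an lc center by Lemma \ref{lem:plt}. Its image contradicts the minimality of $S_1$. Hence $f$ is an isomorphism near $x$, and we may assume that $(X,\Delta)$ is affine and dlt. By Lemma \ref{lem:perturb} we may further assume that $S_1$ and $S_2$ are its only lc centers.

Next we use tie-breaking. Choose a good log resolution $g\colon X'\to X$ such that $\fm_x\sO_{X'}=\sO_{X'}(-F)$ is invertible, and an exceptional $\bQ$-divisor $G$ with $-G$ ample. Write $K_{X'}+\Delta'=g^*(K_X+\Delta)$. The exceptional coefficients of $\Delta'$ are less than $1$. For $n>0$, let $c>0$ be maximal such that all coefficients of $\Delta'+c(nF+G)$ are at most $1$. After taking $n$ large and perturbing $G$, exactly one exceptional divisor has coefficient $1$, and it lies over $x$.

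Let $H\sim_\bQ -c(nF+G)$ be a general effective $\bQ$-divisor with small coefficients. Then $(X,\Delta+g_*H)$ is lc and $g$ is a good log resolution of it. Apply Theorem \ref{thm:dlt} to this pair. We get a new morphism $f\colon Y\to X$ with a single exceptional divisor $E$, such that $E=f^{-1}(x)$ as sets and $-E$ is ample. The pair $(Y,E+f_*^{-1}\Delta)$ is dlt, and
$$K_Y+E+f_*^{-1}\Delta=f^*(K_X+\Delta)+\alpha E\quad\text{with }\alpha>0.$$

This pair has no zero-dimensional lc center. Indeed, such a point would lie on a curve of $f_*^{-1}S_1\cap f_*^{-1}S_2$ not contained in $E$, and the image of that curve would be an lc center of $(X,\Delta)$.

Let $\Theta$ be the different of $f_*^{-1}\Delta$ on the normalization $E^\nu$. By adjunction $(E^\nu,\Theta)$ is plt, so its non-klt locus is the disjoint union of the components of $\fl{\Theta}$. There are at least two of them, because $f_*^{-1}S_1$ and $f_*^{-1}S_2$ meet $E$ along distinct curves. Since $-(K_{E^\nu}+\Theta)$ is ample, this contradicts Theorem \ref{thm:surfaces}\eqref{s:conn}.
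\end{proof}

\subsection{Frobenius splittings of the projective line}
We denote by $\mathcal{C}$ the Cartier operator on rational differential forms of top degree. Let $\eta\neq 0$ be a rational $1$-form on $\Gamma=\bP^1$ and put $K_\Gamma=\dv\eta$. Define $\varphi\colon k(\Gamma)\to k(\Gamma)$ by $\mathcal{C}(h\eta)=\varphi(h)\eta$.

We say that an effective $\bQ$-divisor $\Psi$ on $\Gamma$ is \emph{$F$-regular} if $(\Gamma,\Psi)$ is globally $F$-regular \cite{SS10}. By duality, this means that for every effective divisor $R$ there are $q=p^e$ and $h\in k(\Gamma)$ with
\begin{equation}\label{eq:split}
\dv h\geq (q-1)K_\Gamma+q\Psi+R\qquad\text{and}\qquad\varphi^e(h)=1.
\end{equation}
Enlarging $R$ forces $e$ to be as large as we wish. The property passes to smaller effective divisors. It also survives the addition of a sufficiently small multiple of a given effective divisor \cite[Corollary 6.1]{SS10}.

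A coefficient is \emph{standard} if it equals $1-\frac1r$ for an integer $r\geq 1$. We call an effective $\bQ$-divisor on $\Gamma$ \emph{heavy} if it is at least $\frac12P_1+\frac23P_2+\frac23P_3$ for three distinct points $P_i$. A heavy divisor of degree $2$ has all coefficients $\leq\frac56$. A heavy divisor of degree less than $2$ has all coefficients $<\frac56$.

The following lemma is the source of the hypothesis $p>2$.

\begin{lemma}\label{lem:P1}
Assume that $p>2$. Let $\Sigma$ be a divisor on $\bP^1$ with standard coefficients and degree less than $2$, which is not $F$-regular. Then $\Sigma$ is heavy and its support consists of three points. Moreover, if $\Sigma(P)=1-\frac1r>0$, then $\Sigma-\frac1rP$ is $F$-regular.
\end{lemma}
\begin{proof}
By \cite[Theorem 4.2]{Wat91}, a standard divisor of degree less than $2$ is $F$-regular in each of the following cases: it has at most two points; it has coefficients $(\frac12,\frac12,1-\frac1n)$ and $p>2$; or $p>5$. Thus $p\in\{3,5\}$, and $\Sigma$ has coefficients $(\frac12,\frac23,1-\frac1n)$ with $3\leq n\leq 5$.

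Lowering the first coefficient leaves two points. Lowering the second gives a divisor below $(\frac12,\frac12,1-\frac1n)$. Lowering the third gives a divisor at most $(\frac12,\frac23,\frac35)$, so it remains to treat this triple.

Suppose that $x^ay^b(x-y)^c\notin(x^q,y^q)$. Then $\bP^1$ with the coefficients $\frac1{q-1}(a,b,c)$ at three points is globally sharply $F$-split. By \cite[Theorem 3.9]{SS10}, any triple of strictly smaller coefficients is $F$-regular.
\begin{itemize}
\item For $p=3$ and $q=9$, the polynomial $x^5y^5(x-y)^6=x^5y^5(x^3-y^3)^2$ contains the term $-2x^8y^8$. We have $\frac58>\frac12$, $\frac58>\frac35$ and $\frac68>\frac23$.
\item For $p=5$ and $q=25$, the polynomial $x^{13}y^{17}(x-y)^{15}=x^{13}y^{17}(x^5-y^5)^3$ contains the term $-3x^{23}y^{22}$. We have $\frac{13}{24}>\frac12$, $\frac{17}{24}>\frac23$ and $\frac{15}{24}>\frac35$.\qedhere
\end{itemize}
\end{proof}

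\section{Divisorial centers on threefolds}

Let $(X,S+B)$ be an lc threefold such that the prime divisor $S$ is a minimal lc center, and let $T$ be the normalization of $S$. Call a divisor on $X$ \emph{admissible} if $S$ is not one of its components. Lemma \ref{lem:plt} applies at the generic point of every curve in $S$. Hence every admissible $\bQ$-divisor $G$ restricts to a $\bQ$-divisor $G_T$ on $T$, whether or not $G$ is $\bQ$-Cartier.

\begin{theorem}\label{thm:divisor}
In this situation, assume that $p>2$. Then $S$ is normal.

Moreover, let $D$ be an admissible $\bQ$-Cartier Weil divisor. Suppose that the restriction map $\sO_X(D)\to\sO_S(\fl{D_S})$ is not surjective at a closed point $x\in S$. Then:
\begin{enumerate}
\item $D_S$ is Cartier at $x$, and the stalk of the image at $x$ is $\fm_x\cdot\sO_S(D_S)_x$;
\item every Koll\'ar component of $(S,\Diff_S(B))$ at $x$ has a heavy different.
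\end{enumerate}
\end{theorem}

\begin{proof}
We localize $X$ at a closed point $x\in S$. By Lemma \ref{lem:unibranch} the scheme $T$ is then local, say with closed point $t$. We identify sheaves on $X$ and $T$ with their modules of sections.

Put $\Theta_0=\Diff_T(0)$ and $\Theta=\Diff_T(B)=\Theta_0+B_T$. The pair $(T,\Theta)$ is klt. Fix any Koll\'ar component $\Gamma\subset T'$ of it at $t$, with contraction $\pi\colon T'\to T$ and valuation $v=\operatorname{ord}_\Gamma$. For a $\bQ$-divisor $M$ on $T$ we set $M_\Gamma=(\pi_*^{-1}M)|_\Gamma$, and for admissible $G$ we set $G_\Gamma=(G_T)_\Gamma$. Let
$$\Xi_0=\Diff_\Gamma(\pi_*^{-1}\Theta_0),\qquad \Xi=\Diff_\Gamma(\pi_*^{-1}\Theta)=\Xi_0+B_\Gamma.$$

\medskip
\textsc{Step 1: Leading terms of sections that come from $X$.}
Choose a rational $3$-form $\omega$ on $X$ with a simple pole along $S$, and let $\theta$ be its residue. After multiplying $\omega$ by a rational function, we may assume that $\theta$ has a simple pole along $\Gamma$. Let $\eta$ be the residue of $\theta$. We use $\omega$, $\theta$ and $\eta$ to define all canonical divisors. Then $A=-(K_X+S)$ is admissible, and
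$$A_T=-(K_T+\Theta_0),\qquad A_\Gamma=-(K_\Gamma+\Xi_0).$$

For an admissible Weil divisor $G$, let $N(G)\subseteq\sO_T(\fl{G_T})$ be the image of $\sO_X(G)$ in $k(T)$. It is a non-zero $\sO_S$-module. Let $N^-(G)$ be the largest $\sO_T$-module contained in $N(G)$, and let $N^+(G)=\sO_T\cdot N(G)$. The module $N^-(G)$ is non-zero, since it contains the product of $N(G)$ with the conductor of $\sO_S\subseteq\sO_T$. Define $k$-vector spaces
$$L^\pm(G)=\{h|_\Gamma \mid h\in N^\pm(G),\ v(h)\geq 0\}\subseteq H^0(\Gamma,\fl{G_\Gamma}).$$
From $N(G)N(G')\subseteq N(G+G')$ we obtain
\begin{equation}\label{eq:mult}
N^\pm(G)N^+(G')\subseteq N^\pm(G+G'),\qquad L^\pm(G)L^+(G')\subseteq L^\pm(G+G').
\end{equation}

Let $q=p^e$ and $h\in\sO_X(qG+(q-1)A)$. Then $\dv(h\omega)\geq -q(G+A)-S$. Therefore $\dv\mathcal{C}^e(h\omega)\geq -(G+A)-S=K_X-G$, which says that $\mathcal{C}^e(h\omega)\in\sO_X(G)\cdot\omega$. Define $\Phi\colon k(T)\to k(T)$ by $\mathcal{C}(h\theta)=\Phi(h)\theta$. The Cartier operator commutes with residues of logarithmic forms, so
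$$\Phi^e\big(N(qG+(q-1)A)\big)\subseteq N(G).$$
The same inclusion holds for $N^-$, because $\Phi^e$ takes $\sO_T$-modules to $\sO_T$-modules. Taking residues once more, now along $\Gamma$, gives
\begin{equation}\label{eq:cartier}
\varphi^e\big(L^-(qG+(q-1)A)\big)\subseteq L^-(G).
\end{equation}

\medskip
\textsc{Step 2: A supply of complete linear systems.}
Since $-\Gamma$ is $\pi$-ample, there is $\rho\geq 1$ such that $\rho\Gamma$ is Cartier and
$$H^0(T',\sO_{T'}(-i\Gamma))\longrightarrow H^0(\Gamma,\sO_{T'}(-i\Gamma)|_\Gamma)$$
is surjective for every multiple $i\geq 0$ of $\rho$. Suppose that $g\in N^\pm(G)$ satisfies $v(g)=-i$ for such an $i$. Multiplying $g$ by the elements of $H^0(T',\sO_{T'}(-i\Gamma))\subseteq\sO_T$, we find
\begin{equation}\label{eq:supply}
L^\pm(G)\supseteq H^0(\Gamma,Q),\quad\text{where } Q=-(\dv g)_\Gamma\text{ has degree }-i\,\Gamma^2.
\end{equation}

\begin{claim}\label{claim:supply}
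The following hold.
\begin{enumerate}
\item\label{c:D} Let $D$ be an admissible $\bQ$-Cartier Weil divisor with $D_T\geq 0$. For some $r\geq 1$, the divisor $rD_\Gamma$ is integral and $L^+(rD)=H^0(\Gamma,rD_\Gamma)$.
\item\label{c:A} For some $m_0\geq 1$, the divisor $m_0\Xi$ is integral and $L^+(m_0A)$ contains $H^0(\Gamma,-m_0(K_\Gamma+\Xi))$.
\item\label{c:G} Let $G$ be an admissible Weil divisor and let $m,d\geq 1$. There are a positive multiple $a$ of $m$ and a divisor $Q$ of degree at least $d$ such that $L^-(G+aA)\supseteq H^0(\Gamma,Q)$.
\end{enumerate}
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
For \eqref{c:D}, apply \eqref{eq:supply} to the restriction of a generator of $\sO_X(rD)$, with $r$ sufficiently divisible.

As $B-A=K_X+S+B$ is $\bQ$-Cartier, there are $m_0\geq 1$ and $b\in N(m_0A)$ with $\dv b=m_0(K_T+\Theta)$. The coefficient of $\Gamma$ in $K_{T'}$ is $-1$. Hence $v(b)=-m_0\alpha$, where $\alpha>0$ is the log discrepancy of $\Gamma$ with respect to $(T,\Theta)$. After replacing $b$ by a power and $m_0$ by the corresponding multiple, $\rho$ divides $v(b)$. Applying \eqref{eq:supply} to $b$ proves \eqref{c:A}.

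The semigroup $v(\sO_T\setminus\{0\})$ generates the group $\bZ$, so it surjects onto $\bZ/\rho\bZ$. Thus there is a non-zero $g\in N^-(G)$ with $\rho\mid v(g)$. For \eqref{c:G}, apply \eqref{eq:supply} to $gb^{a/m_0}\in N^-(G+aA)$, where $a$ is a large multiple of $mm_0$.
\end{proof}

For each $m\geq 1$ with $L^+(mA)\neq 0$, define
$$\Sigma_m=\frac1m\min\{\dv u-mK_\Gamma\mid 0\neq u\in L^+(mA)\},$$
and let $\Sigma=\inf_m\Sigma_m$. Both operations are performed coefficientwise, so $\Sigma$ is a priori a real divisor. By definition $L^+(mA)$ is a base-point-free subspace of $H^0(\Gamma,-m(K_\Gamma+\Sigma_m))$.

We have $\Sigma_m\geq\Xi_0$ and $\Sigma_{lm}\leq\Sigma_m$, and Claim \ref{claim:supply}\eqref{c:A} gives $\Sigma_{m_0}\leq\Xi$. Consequently
\begin{equation}\label{eq:sandwich}
0\leq\Xi_0\leq\Sigma\leq\Xi.
\end{equation}
For large $l$ the divisors $\Sigma_{l!}$ are supported in $\Supp\Xi$, and they decrease to $\Sigma$.

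\medskip
\textsc{Step 3: A criterion for being a leading term.}

\begin{claim}\label{claim:lift}
Let $D$ be an admissible $\bQ$-Cartier Weil divisor with $D_T\geq 0$, let $j\geq 0$, and let $u\in k(\Gamma)^\times$. If
$$\big((j+1)\Sigma+jK_\Gamma-\dv u-D_\Gamma\big)_+$$
is bounded above by an $F$-regular divisor, then $u\in L^-(D+jA)$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Since $F$-regularity survives small perturbations, we can fix $m$ such that
$$\Psi=\big((j+1)\Sigma_m+jK_\Gamma-\dv u-D_\Gamma\big)_+$$
is $F$-regular. Put $Q_m=-m(K_\Gamma+\Sigma_m)$, and let $r$ be as in Claim \ref{claim:supply}\eqref{c:D}. For $q=p^e$ set $n=q(j+1)-1$, and write
$$q=rq'+q_0,\qquad n=mn'+n_0\qquad(0\leq q_0<r,\ 0\leq n_0<m).$$
For each of the finitely many pairs $(q_0,n_0)$, Claim \ref{claim:supply}\eqref{c:G} provides a multiple $a$ of $m$ and a divisor $Q$ with $\deg Q\geq\deg Q_m$ such that
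$$H^0(\Gamma,Q)\subseteq L^-\big(q_0D+(n_0+a)A\big).$$

If $V\subseteq H^0(\bP^1,\sO(d))$ is base-point-free and $l\geq d$, then $V\cdot H^0(\sO(l))=H^0(\sO(l+d))$ by the base-point-free pencil trick. So for $e\gg 0$, by \eqref{eq:mult}, the space $L^-(qD+nA)$ contains
$$H^0(\Gamma,Q)\cdot L^+(mA)^{n'-a/m}\cdot L^+(rD)^{q'}
=H^0\big(\Gamma,\,Q+(n'-\tfrac am)Q_m+rq'D_\Gamma\big).$$
The divisor on the right differs from $qD_\Gamma-n(K_\Gamma+\Sigma_m)$ by a $\bQ$-divisor that depends only on $(q_0,n_0)$. Hence there is an effective divisor $R$, independent of $e$, such that for all $e\gg 0$ and $g\in k(\Gamma)^\times$,
\begin{equation}\label{eq:asymptotic}
\dv g\geq n(K_\Gamma+\Sigma_m)-qD_\Gamma+R\quad\Longrightarrow\quad g\in L^-(qD+nA).
\end{equation}

Choose a large $e$ and a function $h$ satisfying \eqref{eq:split} for $\Psi$ and $R$. Then
$$\dv(u^qh)\geq nK_\Gamma+(n+1)\Sigma_m-qD_\Gamma+R.$$
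By \eqref{eq:asymptotic} we get $u^qh\in L^-(qD+nA)$. Since $qD+nA=q(D+jA)+(q-1)A$, the inclusion \eqref{eq:cartier} gives $u=\varphi^e(u^qh)\in L^-(D+jA)$.
\end{proof}

\medskip
\textsc{Step 4: The coefficients of $\Sigma$ are standard.}
By \eqref{eq:sandwich}, the coefficients of $\Sigma$ lie in $[0,1)$ and $\deg\Sigma<2$. Suppose that $\delta=\Sigma(P)$ is not standard. Then there are infinitely many $j\geq 1$ with
$$0<\{j\delta\}<1-\delta.$$
For irrational $\delta$ this follows from density. Otherwise $\delta=a/b$ in lowest terms with $1\leq a\leq b-2$, and any $j$ with $ja\equiv 1\pmod b$ will do. For all these $j$ we have $\fl{(j+1)\delta}=\fl{j\delta}<j\delta$.

Take such a $j$ so large that $\deg\lceil(j+1)\Sigma\rceil\leq 2j$. There is then an integral divisor $\Lambda$ of degree $2j$ with $\Lambda(P)=\fl{(j+1)\delta}$ and with $\Lambda\geq(j+1)\Sigma$ away from $P$. Write $\Lambda=\dv u-jK_\Gamma$. We have
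$$\big((j+1)\Sigma-\Lambda\big)_+=\{(j+1)\delta\}\cdot P,$$
and $cP$ is $F$-regular for every rational $0\leq c<1$. Claim \ref{claim:lift} with $D=0$ shows that $u\in L^-(jA)\subseteq L^+(jA)$. Thus $\Sigma_j(P)\leq\Lambda(P)/j<\delta$, which contradicts the definition of $\Sigma$.

\medskip
\textsc{Step 5: Approximating a given section.}
Let $D$ be any admissible $\bQ$-Cartier Weil divisor.

\begin{claim}\label{claim:approx}
Let $0\neq s\in\sO_T(\fl{D_T})$ and put $M=\dv s+D_T\geq 0$. If $M\neq 0$ or if $\Sigma$ is $F$-regular, then there is $s'\in N^-(D)$ with $v(s-s')>v(s)$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Lift $s$ to a rational function on $X$ and add its divisor to $D$. This reduces us to the case $s=1$ and $D_T=M$, where we must show that $1\in L^-(D)$. If $\Sigma$ is $F$-regular, this is Claim \ref{claim:lift} with $j=0$. So assume that $\Sigma$ is not $F$-regular and that $M\neq 0$. By Step 4 and Lemma \ref{lem:P1}, the support of $\Sigma$ consists of three points $P_1,P_2,P_3$.

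Let $C$ be a component of $M$, and let $P\in\Gamma\cap\pi_*^{-1}C$. By \eqref{eq:index} on $X$ we have $\Theta_0+M\geq C$. By \eqref{eq:sandwich} and \eqref{eq:index} on $T'$ it follows that
$$\Sigma(P)+M_\Gamma(P)\geq\Xi_0(P)+M_\Gamma(P)\geq\Diff_\Gamma(\pi_*^{-1}C)(P)\geq 1.$$

Suppose first that $P$ is one of the $P_i$, with $\Sigma(P)=1-\frac1r$. Then $(\Sigma-M_\Gamma)_+\leq\Sigma-\frac1rP$, which is $F$-regular by Lemma \ref{lem:P1}. Claim \ref{claim:lift} gives $1\in L^-(D)$.

Otherwise $\Sigma(P)=0$, so $M_\Gamma\geq P$. For $i=1,2$ choose $u_i$ with $\dv u_i=P_i-P$. Then
$$(\Sigma-\dv u_i-M_\Gamma)_+\leq(\Sigma-P_i)_+,$$
and the right-hand side is a standard divisor supported at two points. Hence $u_1,u_2\in L^-(D)$ by Claim \ref{claim:lift}. These two functions span $H^0(\Gamma,P)$, which contains $1$.
\end{proof}

\medskip
\textsc{Step 6: Conclusion.}
If $D_T$ is principal and $\Sigma$ is not $F$-regular, let $I=\fm_t\cdot\sO_T(D_T)$. In all other cases let $I=\sO_T(\fl{D_T})$. Claim \ref{claim:approx} applies to every non-zero $s\in I$. The resulting difference $s-s'$ again lies in $I$, since $v(s-s')>v(s)$. By iteration,
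$$I\subseteq N^-(D)+\{g\in\sO_T(\fl{D_T})\mid v(g)\geq i\}\quad\text{for every }i.$$
As $-\Gamma$ is $\pi$-ample, for each $l$ the last summand lies in $\fm_t^l\cdot\sO_T(\fl{D_T})$ once $i$ is large. Krull's intersection theorem now gives $I\subseteq N^-(D)\subseteq N(D)$.

For $D=0$ we obtain that $\sO_S=N(0)$ contains $\fm_t$. It also contains $k$, so $\sO_S=\sO_T$ and $S$ is normal.

For general $D$, assume that $N(D)\neq\sO_T(\fl{D_T})$. Then $D_T$ is principal and $\Sigma$ is not $F$-regular. Since $I$ has colength one, $N(D)=I$. Finally $\Sigma$ is heavy by Lemma \ref{lem:P1}, and hence so is $\Xi$ by \eqref{eq:sandwich}. The Koll\'ar component was arbitrary, so the theorem is proved.
\end{proof}

\section{One-dimensional centers on threefolds}

We first show that the failure of surjectivity allowed by Theorem \ref{thm:divisor} does not affect vanishing over a curve.

\begin{proposition}\label{prop:vanishing}
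Assume that $p>2$. Let $(Y,S+B)$ be an lc threefold such that the prime divisor $S$ is a minimal lc center. Let $f\colon Y\to X$ be a projective morphism to an affine variety with $\dim f(S)=1$. If $D$ is a $\bQ$-Cartier Weil divisor and $D-(K_Y+S+B)$ is $f$-ample, then
$$H^1\big(S,\sO_Y(D)/\sO_Y(D-S)\big)=0.$$
\end{proposition}
\begin{proof}
We may take $D$ admissible. Put $\sG=\sO_Y(D)/\sO_Y(D-S)$. By Theorem \ref{thm:divisor} the surface $S$ is normal, and there is an exact sequence
$$0\to\sG\to\sM=\sO_S(\fl{D_S})\to\bigoplus_{y\in Z}k(y)\to 0,$$
where $Z$ is a finite set along which $D_S$ is Cartier. The pair $(S,\Theta=\Diff_S(B))$ is klt. Choose a non-zero regular function on $f(S)$ that vanishes on $f(Z)$, and let $F$ be its divisor on $S$.

Let $\mu\colon\widetilde S\to S$ be a log resolution for all the divisors involved. For rational $c\geq 0$ put
$$\sM_c=\mu_*\sO_{\widetilde S}\big(K_{\widetilde S}+\lceil\mu^*(D_S-K_S-\Theta-cF)\rceil\big).$$
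Since $F$ is principal, Theorem \ref{thm:surfaces}\eqref{s:van} and the Leray spectral sequence give $H^1(S,\sM_c)=0$.

We have $\sM\subseteq\sM_0$ because $(S,\Theta)$ is klt. Conversely $\sM_0\subseteq\sO_S(\lceil D_S-\Theta\rceil)\subseteq\sM$, because $\{D_S\}\leq\Theta$ by \eqref{eq:index}. So $\sM=\sM_0$ and $H^1(S,\sM)=0$. It remains to show that $H^0(S,\sM)\to\bigoplus_{y\in Z}k(y)$ is surjective. Note that near $Z$, the subsheaf $\sM_c\subseteq\sM$ is the product of $\sM$ with the multiplier ideal of $(S,\Theta+cF)$.

For $y\in Z$, let $\Gamma_y$ be a Koll\'ar component of $(S,\Theta)$ at $y$. Let $c_y>0$ be the number for which $\Gamma_y$ has discrepancy $-1$ with respect to $(S,\Theta+c_yF)$. The different on $\Gamma_y$ of the strict transform of $\Theta+c_yF$ has degree $2$, and it is heavy by Theorem \ref{thm:divisor}. Its coefficients are therefore at most $\frac56$. By Theorem \ref{thm:surfaces}\eqref{s:inv}, the pair $(S,\Theta+c_yF)$ is klt on a punctured neighbourhood of $y$. Hence $y$ is an isolated point of the support of $\sM/\sM_{c_y}$.

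As $H^1(S,\sM_{c_y})=0$, there is a section $s_y\in H^0(S,\sM)$ that generates $\sM$ at $y$ and belongs to $\sM_{c_y}$ away from $y$. In particular, $s_y$ vanishes at every $y'\in Z\setminus\{y\}$ with $c_{y'}\leq c_y$. If we order $Z$ by the values $c_y$, the matrix $(s_y(y'))$ is triangular with non-zero diagonal. This proves the surjectivity.
\end{proof}

\begin{theorem}\label{thm:curve}
Assume that $p>2$. Every one-dimensional minimal lc center $C$ of an lc threefold $(X,\Delta)$ is normal.
\end{theorem}
\begin{proof}
No point of $C$ is an lc center. Working near a point of $C$, we may therefore assume that $X$ is affine and that $(X,\Delta)$ has no zero-dimensional lc centers.

Apply Theorem \ref{thm:dlt} to a good log resolution on which an lc place with center $C$ appears. We get $f\colon Y\to X$ with exceptional divisor $E=\sum_jE_j$, and an ample Cartier divisor $H=-\sum_ja_jE_j$. Put $\Delta_Y=f_*^{-1}\Delta+E$. Each $f(E_j)$ is a curve, and at least one of them is $C$.

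\medskip
\textsc{Step 1: $H^1(Y,\sO_Y(-E))=0$.}
We define a sequence of divisors $G=\sum_jg_jE_j$, starting with $G=0$. Given $G$, choose an index $i$ that minimizes $(g_i+1)/a_i$, call the minimum $\lambda$, and let the next term be $G+E_i$. The successive values of $\lambda$ are positive and non-decreasing. So at each stage
$$0\leq\lambda a_j-g_j\leq 1\ \text{ for all }j,\qquad\lambda a_i-g_i=1.$$
The sequence passes through $-nH$ for every $n\geq 0$.

At a given stage, put $D=-E-G$ and $\Delta'=f_*^{-1}\Delta+\sum_j(\lambda a_j-g_j)E_j$. Then $0\leq\Delta'\leq\Delta_Y$, the pair $(Y,\Delta')$ is dlt, and $E_i$ is a component of $\fl{\Delta'}$. Moreover
$$D-(K_Y+\Delta')\sim_{\bQ,f}\lambda H.$$
Apply Lemma \ref{lem:perturb} with $V=\fl{\Delta'}-E_i$. For small $\epsilon$, the divisor $E_i$ is a minimal lc center of $(Y,\Delta'+\epsilon M)$, and $D-(K_Y+\Delta'+\epsilon M)$ is still ample. By Proposition \ref{prop:vanishing}, the map
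$$H^1(Y,\sO_Y(D-E_i))\longrightarrow H^1(Y,\sO_Y(D))$$
is surjective. Composing these maps, we see that $H^1(Y,\sO_Y(-E))$ is a quotient of $H^1(Y,\sO_Y(-E+nH))$ for all $n\geq 0$. The latter group is zero for $n\gg 0$ by Serre vanishing.

\medskip
\textsc{Step 2: $E$ is Cohen--Macaulay.}
Put $D_i=-\sum_{j<i}E_j$. The sheaf $\sO_E$ has a filtration with graded pieces $\sG_i=\sO_Y(D_i)/\sO_Y(D_i-E_i)$. It suffices to show that each $E_i$ is normal and that $\sG_i$ is reflexive on it.

Apply Lemma \ref{lem:perturb} to $\Delta_Y$ and $V=\fl{\Delta_Y}-E_i$, with $\epsilon\leq\frac16$. We obtain an lc pair $(Y,E_i+B)$ that has $E_i$ as a minimal lc center, and such that $B\geq\frac56E_j$ for all $j\neq i$. By Theorem \ref{thm:divisor} the surface $E_i$ is normal. Away from $\Supp D_i$ we simply have $\sG_i=\sO_{E_i}$.

Now let $y\in E_i\cap E_j$ be a closed point, with $j<i$. As $E_j$ is $\bQ$-Cartier, $y$ lies on a curve in $E_i\cap E_j$. By \eqref{eq:index} this curve has coefficient at least $\frac56$ in $\Diff_{E_i}(B)$. By \eqref{eq:index} again, the different of a Koll\'ar component at $y$ has a coefficient at least $\frac56$. Its degree is less than $2$, so it is not heavy. Theorem \ref{thm:divisor} then gives $\sG_i=\sO_{E_i}(\fl{D_i|_{E_i}})$ at $y$, and this sheaf is reflexive.

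\medskip
\textsc{Step 3: Conclusion.}
For $i\neq j$, every component of $E_i\cap E_j$ is a curve, and it is an lc center of $(Y,\Delta_Y)$ by Lemma \ref{lem:plt}. It is not contracted by $f$, since no point of $X$ is an lc center. In particular, components of $E$ with different images are disjoint. So the union $E_C$ of the components with image $C$ is open and closed in $E$.

By Step 1 the map $H^0(X,\sO_X)\to H^0(E,\sO_E)$ is surjective. It follows that
$$H^0(C,\sO_C)=H^0(E_C,\sO_{E_C}).$$
Let $g$ be a regular function on the normalization of $C$. Its pullback to $E_C$ is regular above the smooth locus of $C$. It is also regular on each component of $E_C$, because these components are normal and dominate $C$. Hence it is regular outside the finitely many points of $\bigcup_{i\neq j}E_i\cap E_j$ that lie above singular points of $C$. By Step 2 it is regular on all of $E_C$. Therefore $g\in H^0(C,\sO_C)$, and $C$ is normal.
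\end{proof}

Zero-dimensional centers are trivially normal. So Theorem \ref{intro:three} follows from Theorems \ref{thm:divisor} and \ref{thm:curve}, together with Lemma \ref{lem:unibranch} for the disjointness of the components of a plt boundary.

\begin{corollary}
If $p>2$, every lc center of a dlt threefold $(X,\Delta)$ is normal.
\end{corollary}
\begin{proof}
Given an lc center $W$, let $V$ be the sum of the components of $\fl{\Delta}$ that do not contain $W$. Every lc center strictly contained in $W$ lies in $V$. Thus $W$ is a minimal lc center of the pair given by Lemma \ref{lem:perturb}.
\end{proof}

\section{Cuspidal minimal centers in dimensions four and five}

We construct the two examples of Theorem \ref{intro:four} simultaneously. In this section $p>0$ is arbitrary, and $a\geq 2$ is an integer prime to $p$. Let $R=\bigoplus_{n\geq 0}R_n$ be one of the following graded rings:
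\begin{itemize}
\item[(I)] the polynomial ring in one variable;
\item[(II)] the homogeneous coordinate ring of a smooth plane cubic.
\end{itemize}
Let $\widetilde U\to U=\Spec R$ be the blow-up of the vertex, and let $U_0\subset\widetilde U$ be the preimage of the vertex. In case (I) the blow-up is an isomorphism. In both cases $\widetilde U$ is smooth, $U_0$ is a smooth prime divisor, and $K_{\widetilde U}+U_0\sim 0$.

Fix $0\neq s\in R_1$. Let $\varepsilon$ be the Euler derivation, which acts on $R_n$ as multiplication by $n$. On $R[x]$ we consider the derivation
$$\partial=s^p\,\partial_x-ax^{a-1}s^{p-1}\,\varepsilon.$$
Let $W=\Spec R[x]^\partial$, and let $C\subset W$ be the image of the line $\{\text{vertex}\}\times\bA^1_x$.

\begin{claim}\label{claim:cusp}
We have $\partial^{[p]}=0$, and the curve $C$ is not seminormal. In case \emph{(I)} we have $C=\Spec k[x^p,x^a]$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
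Put $y=s+x^a$. The fraction field of $R[x]$ is $K_0(x,y)$, where $K_0$ is the field of homogeneous fractions of degree zero of $R$. The derivation $\partial$ kills $K_0$ and $y$. Also $\partial(x)=s^p$, so $\partial^2(x)=0$. The derivation $\partial^{[p]}$ thus vanishes on a set of generators of the field, and so it is zero.

The coordinate ring of $C$ is the image of $R[x]^\partial$ in $(R/R_{>0})[x]=k[x]$. It contains $x^p$, and it contains the image $x^a$ of $y$. Hence $\bA^1_x\to C$ is finite, birational and bijective.

On the other hand, let $g=\sum_ig_ix^i$ with $g_i\in R$. As $a\geq 2$, the coefficient of $x^0$ in $\partial(g)$ is $s^pg_1$. So $\partial(g)=0$ implies $g_1=0$, and $x$ is not a regular function on $C$. This shows that $C$ is not seminormal.

In case (I) we have $R[x]=k[x,y]$, and in these coordinates $\partial=(y-x^a)^p\partial_x$. So $R[x]^\partial=k[x^p,y]$, whose image in $k[x]$ is $k[x^p,x^a]$.
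\end{proof}

\begin{theorem}\label{thm:example}
There is an affine lc pair $(X,\Delta)$ whose unique minimal lc center is isomorphic to $C$. In case \emph{(I)}, $\dim X=4$ and $\Delta$ is a prime divisor. In case \emph{(II)}, $\dim X=5$ and $\Delta=0$.
\end{theorem}
\begin{proof}
\textsc{Step 1: A free $\alpha_p$-action.}
Let $E$ be a supersingular elliptic curve and let $\delta\neq 0$ be an invariant vector field on it, so that $\delta^{[p]}=0$. The derivation $\partial$ lifts to a vector field on $\widetilde U\times\bA^1$ that is tangent to $U_0\times\bA^1$, since this is true of $\partial_x$ and $\varepsilon$. As $\partial$ and $\delta$ commute, the vector field $\xi=\partial+\delta$ satisfies $\xi^{[p]}=0$. It vanishes nowhere, because $\delta$ vanishes nowhere.

Thus $\xi$ defines compatible free $\alpha_p$-actions on $\widetilde U\times\bA^1\times E$ and $U\times\bA^1\times E$. We obtain a proper birational morphism between the normal quotients
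$$\widetilde Z=(\widetilde U\times\bA^1\times E)/\alpha_p\longrightarrow Z=(U\times\bA^1\times E)/\alpha_p.$$
We have $H^0(Z,\sO_Z)=R[x]^\partial$, and the induced morphism $Z\to W$ is projective with one-dimensional fibers.

The quotient morphism $\sigma$ onto $\widetilde Z$ is an $\alpha_p$-torsor, so $\widetilde Z$ is smooth by flat descent. The invariant divisor $U_0\times\bA^1\times E$ descends: it equals $\sigma^*Z_0$ for a prime divisor $Z_0\subset\widetilde Z$, which is smooth for the same reason. The image of $Z_0$ in $W$ is $C$.

An $\alpha_p$-torsor has trivial relative dualizing sheaf. Therefore $\sigma^*(K_{\widetilde Z}+Z_0)$ is linearly equivalent to the pullback of $K_{\widetilde U}+U_0$, which is trivial. Taking norms gives
\begin{equation}\label{eq:CY}
p(K_{\widetilde Z}+Z_0)\sim 0.
\end{equation}

\medskip
\textsc{Step 2: The relative cone.}
Choose an ample line bundle $L$ on $Z$, with pullback $\widetilde L$ on $\widetilde Z$. Put
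$$X=\Spec\bigoplus_{n\geq 0}H^0(Z,L^n),\qquad P=\Spec_{\widetilde Z}\bigoplus_{n\geq 0}\widetilde L^n.$$
The variety $X$ is normal of dimension $\dim U+3$. Projection onto the degree zero part embeds $W$ as a closed subvariety of $X$ of codimension two. The natural morphism $\psi\colon P\to X$ is proper and birational.

Let $P_0\cong\widetilde Z$ be the zero section of $P\to\widetilde Z$, and let $P_1\subset P$ be the preimage of $Z_0$. The pair $(P,P_0+P_1)$ is snc. The divisor $K_P+P_0+P_1$ is linearly equivalent to the pullback of $K_{\widetilde Z}+Z_0$, so it is $\bQ$-linearly trivial by \eqref{eq:CY}. Set $\Delta=\psi_*(P_0+P_1)$. Then $K_X+\Delta\sim_\bQ 0$ and
$$K_P+P_0+P_1=\psi^*(K_X+\Delta).$$
Hence $(X,\Delta)$ is lc, and its lc centers are the images of $P_0$, of $P_1$ and of $P_0\cap P_1\cong Z_0$. The last image is contained in the other two, and it is the curve $C\subset W\subset X$.

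It remains to identify $\Delta$. The divisor $P_0$ is contracted onto $W$ in both cases. In case (I) we have $\widetilde Z=Z$, so $\psi$ is an isomorphism away from $P_0$, and $\Delta=\psi(P_1)$ is a prime divisor. In case (II) the morphism $\widetilde Z\to Z$ contracts $Z_0$, so $P_1$ is $\psi$-exceptional as well, and $\Delta=0$.
\end{proof}

\end{document}
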